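\documentclass[a4paper,oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\osc}{\operatorname*{osc}}

\title[Internal DLA in random environment]{Limit shapes of internal DLA in random environment in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the internal DLA cluster generated by a random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge2$, has a deterministic limit at scale $n^{1/d}$. This happens if and only if the walk converges to Brownian motion up to a time change, locally uniformly in its starting point. The limit is then always an ellipsoid, with no holes and no tentacles. In the plane the uniformity is automatic. As a consequence we obtain the almost sure shape theorem for weak symmetric disorder in dimension $d\ge3$ and for balanced environments.
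\end{abstract}
\maketitle

\section{Introduction}

Internal diffusion limited aggregation \cite{MD,DF} grows a set $A(n)$ by sending $n$ walkers from the origin, each of which settles on the first vacant site it meets. For simple random walk, Lawler, Bramson and Griffeath \cite{LBG} proved that $A(n)$ is asymptotically a ball, and the error is now known to be at most logarithmic \cite{AG,JLS}. Enriquez, Lucas and Simenhaus \cite{ELS} found that on the line an arbitrarily weak disorder destroys this picture. When the walkers perform Sinai's walk in a common environment, the position of the cluster remains random and follows the Arcsine law. Two questions follow. In higher dimension, when does a deterministic limit survive the disorder? And which shapes can occur?

The shape theorems known in random media of dimension at least two concern reversible walks: supercritical percolation \cite{Sh,DLYY} and mated-CRT maps \cite{BG}. Their proofs use estimates on the Green function and on harmonic functions that reversibility makes available. A general random walk in random environment is not reversible and has no explicit invariant measure. To our knowledge no shape theorem was known for such a walk when $d\ge2$. (For cookie walks on $\Z$, see \cite{RS}.)

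We answer both questions for uniformly elliptic environments with a finite range of dependence. A qualitative invariance principle, with no rate and no control of time, implies the shape theorem in the strong form of \cite{LBG} (Theorem \ref{th:shape}). Conversely, if the cluster has any deterministic limit, even in a weak sense, then this invariance principle holds (Theorem \ref{th:equiv}). Ellipsoids are therefore the only possible limits, although non-stationary environments can produce other shapes, such as a diamond \cite{KL}. Combined with the work of Baur and Bolthausen \cite{BB}, which follows \cite{BK,BZ}, this shows that weak symmetric disorder leaves the shape theorem intact in dimension $d\geq3$ (Corollary \ref{cor}). An example is the walk with a small drift $\pm\varepsilon e_1$ chosen by a fair coin at each site, which in dimension one is Sinai's walk.

The difficulty is that an invariance principle only sees macroscopic sets, while the shape theorem requires every site to be filled, including the one at the top of the highest hill of the environment. We show that when $d\ge2$ the walk can go around such obstacles at every scale at a small cost. Several tools come from earlier work. The counting argument for the inner bound is that of \cite{LBG}, and the passage from inner to outer bounds follows Duminil-Copin, Lucas, Yadin and Yehudayoff \cite{DLYY}. The detours are those of Antal and Pisztora \cite{AP}. Renormalization with one bad box is standard in this field \cite{BZ}. The derivation of a Harnack inequality from an oscillation estimate goes back to \cite{FS}, and was carried out for balanced environments in \cite{BCDG}.

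We prove no new invariance principle for a specific model. Nor do we treat walks with nonzero velocity, for which a different scaling is needed even without disorder \cite{Lu}.

\section{Notations and main results}

Let $d\ge2$. An environment $\omega$ assigns to each $x\in\Z^d$ a probability vector $(\omega(x,e))_e$ indexed by the $2d$ unit vectors. Under the \textit{quenched law} $P^x_\omega$, the walk $X$ starts at $x$ and steps from $y$ to $y+e$ with probability $\omega(y,e)$. The law $\IP$ of the environment satisfies:
\begin{enumerate}
\item[(i)] there is $\kappa>0$ such that $\omega(x,e)\ge\kappa$ almost surely;
\item[(ii)] $\IP$ is invariant under translations;
\item[(iii)] there is $r_0$ such that the restrictions of $\omega$ to two sets at distance at least $r_0$ are independent.
\end{enumerate}
Assumptions (ii) and (iii) hold for i.i.d.\ environments. No symmetry or reversibility is assumed.

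Given $\omega$, let $X^1,X^2,\dots$ be independent walks started at $x$. Set $A_x(0)=\emptyset$ and
\[
\theta_j=\inf\{t\ge0: X^j_t\notin A_x(j-1)\},\qquad A_x(j)=A_x(j-1)\cup\{X^j_{\theta_j}\}.
\]
We write $A(n)=A_0(n)$. The law of this construction is denoted by $P_\omega$, and $P=\int P_\omega\,d\IP$ is the \textit{annealed law}.

Let $\Sigma$ be a positive definite matrix with determinant one. We use the norm $|x|=(x\cdot\Sigma^{-1}x)^{1/2}$ and the balls $B(x,r)=\{y\in\Z^d:|y-x|<r\}$, which are ellipsoids. Brownian motion always has covariance $\Sigma$, so that it is isotropic for this norm. Let $r_n$ be the radius for which $\{x\in\R^d:|x|<r_n\}$ has volume $n$. The shape theorem is the statement
\begin{equation}\label{eq:shape}
B(0,(1-\epsilon)r_n)\subset A(n)\subset B(0,(1+\epsilon)r_n).
\end{equation}

The cluster does not depend on the speed of the walkers. We therefore regard trajectories as curves, with the uniform distance minimized over increasing reparametrizations. Under $P^x_\omega$, interpolate $(X-x)/R$ linearly and stop it on the unit sphere. Let $\cD(x,R)$ be the Prokhorov distance between the law of this curve and that of Brownian motion stopped on the unit sphere. We consider the \textit{invariance principle} and its \textit{uniform} version, as $R\to\infty$:
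\begin{gather}
\cD(0,R)\to0, \tag{IP}\\
\max_{x\in B(0,kR)}\cD(x,R)\to0\quad\text{for every }k. \tag{UIP}
\end{gather}
Each may hold in $\IP$-probability or $\IP$-almost surely. The usual quenched invariance principle implies (IP) almost surely.

\begin{theorem}\label{th:shape}
If {\rm(UIP)} holds in probability, then for every $\epsilon>0$ the inclusions \eqref{eq:shape} hold with $P$-probability tending to one. If {\rm(UIP)} holds almost surely, then $P$-almost surely they hold for all large $n$.
\end{theorem}

We say that the cluster \textit{has a deterministic limit} if there are a probability measure $\nu$ on $\R^d$ and a constant $C_0$ such that
\[
\frac1n\sum_{y\in A(n)}\delta_{y/n^{1/d}}\to\nu\ \text{ weakly in $P$-probability},\qquad
P\Big(\max_{y\in A(n)}\|y\|_\infty\le C_0n^{1/d}\Big)\to1 .
\]

\begin{theorem}\label{th:equiv}
The following are equivalent.
\begin{enumerate}
\item[(a)] The cluster has a deterministic limit.
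\item[(b)] For some $\Sigma$, {\rm(IP)} holds in probability, and $P(A(n)\subset B(0,Cn^{1/d}))\to1$ for some $C$.
\item[(c)] For some $\Sigma$, {\rm(UIP)} holds in probability.
\item[(d)] For some $\Sigma$ and every $\epsilon>0$, \eqref{eq:shape} holds with $P$-probability tending to one.
\end{enumerate}
The matrix $\Sigma$ is the same in {\rm(b)--(d)}, and $\nu$ is uniform on the corresponding ellipsoid of volume one. When $d=2$, {\rm(IP)} implies {\rm(UIP)}, in probability as well as almost surely. Hence in the plane {\rm(a)--(d)} are equivalent to {\rm(IP)} in probability.
\end{theorem}

We do not know whether (IP) alone implies (UIP) when $d\ge3$.

\begin{corollary}\label{cor}
In each of the following cases there is a matrix $\Sigma$ such that, $P$-almost surely, for every $\epsilon>0$, \eqref{eq:shape} holds for all large $n$.
\begin{enumerate}
\item[(1)] $d\ge3$, the environment is i.i.d., the law of $\omega(0,\cdot)$ is invariant under the reflections in the coordinate hyperplanes, and $|\omega(0,e)-\frac1{2d}|\le\varepsilon_0$ for a small constant $\varepsilon_0=\varepsilon_0(d)>0$.
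\item[(2)] $d\ge2$, {\rm(i)--(iii)} hold, and $\omega(x,e)=\omega(x,-e)$ for all $x$ and $e$.
\end{enumerate}
If moreover $\IP$ is invariant under permutations of the coordinates, the limit is a Euclidean ball.
\end{corollary}

\section{Proof of Theorem \ref{th:shape}}

There are three steps. We first bound from below the probability of reaching any given site. We then establish a mean value inequality for these hitting probabilities, and finally we localize the cluster.

Constants $c,C$ may depend on $\IP$ and $\Sigma$. A \textit{dyadic} number is a power of two, and in this section $R$ is dyadic and large. We enlarge $r_0$ so that any two sites are joined by a shortest lattice path staying within $r_0$ of the segment between them.

A function $h$ is \textit{harmonic} at $x$ if $h(x)=\sum_e\omega(x,e)h(x+e)$, and \textit{superharmonic} if $\ge$ holds. We use the maximum principle in the following form: if $h$ is harmonic in a finite set $D$ and $y\in D$, then some nearest-neighbour path from $y$ to $D^c$ lies in $\{h\ge h(y)\}$.

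Fix a dyadic $M$ such that, for every $r$, rounding to the grid $(r/M)\Z^d$ moves points by less than $r/2$. For dyadic $r\ge M$, a \textit{net ball} of radius $r$ is a ball $B(z,r)$ centred on this grid. Two points of a grid are \textit{$*$-adjacent} if they differ by at most one step in each coordinate.

\subsection{Good environments}

We treat both modes of convergence at once. A function $q\ge0$ on dyadic numbers is \textit{negligible} if $q(R)\to0$, when (UIP) is assumed in probability, and if $\sum_Rq(R)<\infty$, when it is assumed almost surely. Events indexed by $R$ are \textit{rare} if their probabilities are negligible. Negligibility is preserved by finite sums, by rescaling $R$ by a fixed dyadic factor, and by the operation
\[
q\longmapsto\sum_{s\le R\text{ dyadic}}(s/R)^cq(s),\qquad c>0 .
\]

A ball $B(x,r)$ is \textit{$\alpha$-good} if $\cD(y,r)\le\alpha$ for all $y\in B(x,r)$. This depends only on the environment in $B(x,2r)$. From any point of such a ball, the walk can be coupled with Brownian motion so that, with probability at least $1-\alpha$, the two curves are $\alpha r$-close until they have moved a distance $r$.

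\begin{lemma}\label{lem:good}
For each $\alpha>0$, the event that $B(0,R)$ is not $\alpha$-good is rare.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:good}]
Only the almost sure case needs an argument. Choose sites $x_R$ with $|x_R|=10R+O(1)$. For large dyadic $R$, the events that $B(x_R,R)$ is not $\alpha$-good are independent. By (UIP) only finitely many of them occur. The second Borel--Cantelli lemma shows that their probabilities are summable.
\end{proof}

Put $\gamma=1/(2d-1)$ and $w(s)=s^{1-\gamma}R^\gamma$.

\begin{lemma}\label{lem:cross}
Consider a translation covariant property of balls $B(x,r)$ that depends only on the environment in $B(x,kr)$, for a fixed $k$. Assume that its failure for $B(0,R)$ is rare. Then there is $L$ such that the following holds outside a rare event. For every dyadic $s\in[L,R/L]$, every nearest-neighbour path that starts in $B(0,4R)$ and has diameter at least $w(s)$ meets a net ball of radius $s$ having the property.
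\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:cross}]
Let $q(s)$ be the probability of failure and $N=R/s$. Rounding an offending path to the grid produces a self-avoiding $*$-path of at least $cN^\gamma$ centres, issued from one of $CN^d$ points, at all of which the property fails. A fixed proportion of these failures are independent. The probability is thus at most $CN^d(Cq(s)^c)^{cN^\gamma}$. This is at most $q(s)/N$ when $s,N\ge L$ and $L$ is large. We sum over $s$.
\end{proof}

Fix a dyadic $T\ge8$ so large that Brownian motion started in the unit ball reaches radius $1/(2T)$ before radius $3$ with probability at least $2T^{3/2-d}$. Put $a=(d-\frac32)\log T$ and define the cost of one scale by
\[
U(x,r)=-\log\min_{y\in B(x,r)}P^y_\omega\big(X\text{ enters }B(x,r/T)\text{ before leaving }B(x,4r)\big).
\]
It depends only on the environment in $B(x,4r)\setminus B(x,r/T)$. Ellipticity gives $U(x,r)\le Cr$ for $r\ge r_0$. If $B(x,8r)$ is $\alpha$-good, with $\alpha$ small and $r$ large, then $U(x,r)\le a$. The next lemma is false for Sinai's walk.

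\begin{lemma}\label{lem:cost}
For every $\lambda>0$, the function $\varphi(R)=\E\big[e^{\lambda U(0,R)};\,U(0,R)>a\big]$ is negligible.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:cost}]
Write $U=U(0,R)$. Tile $\Z^d$ by cubes of dyadic side $s$, and put $N=R/s$. Fix $b$ such that the union of two touching cubes has diameter at most $bs/4$. Call a cube $Q$ \textit{open} if, from every $y\in Q$, the walk enters any prescribed cube touching $Q$ before leaving $B(y,bs)$ with probability at least $c_0$. Otherwise $Q$ is \textit{closed}. For a small constant $c_0$, Lemma \ref{lem:good} shows that $p(s)=\IP(Q\text{ is closed})$ is negligible. From a closed cube the same move has probability at least $\kappa^{Cs}$. The states of the cubes have a range of dependence bounded uniformly in $s$. We declare open all cubes that do not meet $B(0,4R)$; they are never used.

\smallskip
\textit{Going around closed cubes.} We claim that there are constants $N_0,p_0,c_1,C_1$ such that
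\begin{equation}\label{eq:peierls}
\IP(U>C_1N)\le p(s)^{c_1N}\qquad\text{if }N\ge N_0\text{ and }p(s)\le p_0 .
\end{equation}
Let $\beta\in(0,\frac12)$ be small in terms of $T$. Let $F$ be the event that some $*$-connected set of $n\ge N$ cubes meeting $B(0,4R)$ contains at least $\beta n$ closed cubes. Counting lattice animals,
\[
\IP(F)\le CN^d\sum_{n\ge N}\big(Cp(s)^{c\beta}\big)^n\le p(s)^{c_1N}
\]
if $p_0$ is small. Suppose that $F$ does not occur. Then every closed $*$-cluster has fewer than $\beta N$ cubes.

Define the \textit{hull} of a cluster by adding to it the finite nearest-neighbour components of its complement. Hulls are nested or disjoint, and have diameter at most $C\beta R$. A walk started in $B(0,R)$ almost surely leaves the maximal hull containing it, if there is one. It thus reaches a cube $Q$ outside all hulls after moving at most $C(\beta R+s)$. For $\beta$ small and $N_0$ large, there is also a cube $Q'\subset B(0,R/T)$ outside all hulls.

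Join $Q$ to $Q'$ by a nearest-neighbour path of at most $CN$ cubes following a segment. This path and the closed clusters it meets form a $*$-connected set. As $F$ fails, these clusters contain at most $CN$ cubes in all. For a finite $*$-connected set in dimension $d\ge2$, the sites outside its hull that are $*$-adjacent to it form a connected set \cite[Lemma 2.23]{Ke}. For a closed cluster they are open cubes. We can therefore go around each maximal hull met by the path. This gives a $*$-path of at most $CN$ open cubes from $Q$ to $Q'$ inside $B(0,2R)$. The walk follows it with probability at least $c_0^{CN}$, which proves \eqref{eq:peierls}.

\smallskip
\textit{Crossing few closed cubes.} We claim that for every $\delta>0$ there is $c_\delta>0$ such that, for large $R$,
\begin{equation}\label{eq:lyap}
\IP(U>\delta R)\le e^{-c_\delta R^d}.
\end{equation}
Fix $s$ and put $\eta=p(s)+1/s$. Outside an event of probability $e^{-cN^d}$, with $c$ depending on $s$, there are at most $C\eta N^d$ closed cubes. Given $y\in B(0,R)$, choose $z$ uniformly in $\{z\in\R^d:|z|<R\}$ and consider the broken line from $y$ to $z$ to $0$. A cube at distance $is$ from $\{y,0\}$ meets this line with probability at most $C(1+i)^{1-d}$. The sum of these bounds over any $n$ cubes is at most $Cn^{1/d}$. So for some $z$ the line meets at most $C\eta^{1/d}N$ closed cubes, and at most $CN$ cubes in total. Following it gives
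\[
U\le CN+Cs\eta^{1/d}N=CR\,(1/s+\eta^{1/d}).
\]
This is at most $\delta R$ when $s$ is large, which proves \eqref{eq:lyap}.

\smallskip
\textit{Conclusion.} Enlarge $N_0$ so that it is dyadic and $c_1N_0\ge2$. Choose $p_1\le p_0$ with $p_1^{c_1/2}\le e^{-2\lambda C_1-1}$, and a dyadic $L_1$ such that $p(s)\le p_1$ for $s\ge L_1$. The contribution of $\{a<U\le C_1N_0\}$ to $\varphi(R)$ is negligible by Lemma \ref{lem:good}. For dyadic $N\in[N_0,R/L_1]$, \eqref{eq:peierls} gives
\[
\E\big[e^{\lambda U};\,C_1N<U\le2C_1N\big]\le e^{-N}p(R/N),
\]
and the sum of these terms is negligible. Finally, \eqref{eq:peierls} with $s=L_1$ gives $\IP(U>C_1R/L_1)\le e^{-c'R}$ for some $c'>0$. Apply \eqref{eq:lyap} with $\delta=c'/(2\lambda)$. As $U\le CR$, the remaining contribution is at most $e^{-c'R/2}+e^{C\lambda R-c_\delta R^d}$, which is negligible since $d\ge2$.
\end{proof}

\begin{proposition}\label{prop:hit}
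Outside a rare event, the following holds. For every $h\ge0$ superharmonic in $B(0,10R)$, every $z\in B(0,R)$ and every $s\in[1,R]$,
\[
\min_{B(z,s)}h\le C(R/s)^{d-1}\min_{B(0,R)}h,\qquad h(z)\le CR^{d-1}\min_{B(0,R)}h .
\]
\end{proposition}
\begin{proof}[Proof of Proposition \ref{prop:hit}]
Put $R_j=2RT^{-j}$, and consider the integers $J\ge1$ with $R_J\ge2r_0$. For each of them choose a maximal $R_J$-separated subset $\mathcal N_J$ of $B(0,R)$. It has at most $CT^{dJ}$ points. For $x\in\mathcal N_J$ and $j<J$, let $W_j=U(x,R_j)\mathbf 1_{\{U(x,R_j)>a\}}$. The $W_j$ with $j$ of a given parity are independent, because they depend on well separated annuli.

Take $\lambda=4(d+2)$, and let $S$ be the sum of the $W_j$ over one parity. Since $\varphi\to0$,
\[
\E\, e^{\lambda S}-1\le\prod_{j<J}(1+\varphi(R_j))-1\le C2^J\sum_{j<J}\varphi(R_j).
\]
Markov's inequality for $e^{\lambda S}-1$ and a union bound give
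\[
\IP\Big(\exists J,\ \exists x\in\mathcal N_J:\ \sum_{j<J}W_j>\frac J2\log T\Big)
\le C\sum_JT^{dJ}\,T^{-(d+2)J}\,2^J\sum_{j<J}\varphi(R_j)\le C\sum_jT^{-j}\varphi(R_j).
\]
This is negligible by Lemma \ref{lem:cost}.

Outside this event, $\sum_{j<J}U(x,R_j)\le(d-1)J\log T$. By the strong Markov property, a walk started in $B(0,R)$ then enters $B(x,R_J)$ before leaving $B(0,10R)$ with probability at least $T^{-(d-1)J}$. Given $z$ and $s$, take the smallest $J$ with $2R_J\le s$, and $x\in\mathcal N_J$ within $R_J$ of $z$. Optional stopping gives the first inequality. If this $J$ is not admissible, then $s$ is bounded. In that case we use the largest admissible $J$ and reach $z$ itself by ellipticity. This also gives the second inequality.
\end{proof}

\subsection{A mean value inequality}

Fix a dyadic $K\ge8$ such that the Brownian exit laws from a ball of radius $K/4$, started at two points of the concentric unit ball, can be coupled to agree with probability $19/20$. Write $\bar B$ for a ball together with its neighbouring sites. Say that $B(x,r)$ is \textit{$c$-mixing} if every $h$ harmonic in $B(x,Kr)$ satisfies
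\[
\osc_{B(x,r)}h\le(1-c)\osc_{\bar B(x,Kr)}h .
\]
This depends only on the environment in $B(x,Kr)$. \textit{Mixing} means $\frac12$-mixing.

\begin{lemma}\label{lem:mix}
The event that $B(0,R)$ is not mixing is rare.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:mix}]
Let $r$ be dyadic and large, $r'=T_1r$ with $T_1$ a large dyadic constant, and $c\le\frac12$. Suppose that
\begin{itemize}
\item $B(x,2Kr')$ is $\alpha$-good, with $\alpha$ small in terms of $T_1$;
\item among the net balls of radius $r$ centred in $B(x,Kr')$, those that are not $c$-mixing have their centres within $3Kr$ of a single point $x_*$.
\end{itemize}
We show that $B(x,r')$ is then $1.3c$-mixing. Let $h$ be harmonic in $B(x,Kr')$, with oscillation $1$ on $\bar B(x,Kr')$. Take $u\in B(x,Kr'/3)$ and $y,y'\in B(u,r')$, and run walks from $y$ and $y'$ until they leave $B(u,Kr'/4)$.

The corresponding Brownian exit points can be made equal with probability $19/20$. They lie within $4Kr$ of $x_*$ with probability at most $CT_1^{1-d}\le1/100$. Each walk can be coupled to exit within $r/4$ of its Brownian motion with probability $99/100$. So with probability at least $9/10$, both walks exit in the same $c$-mixing net ball $B(z,r)$, where $|z-u|\le Kr'/4+r$. Since $\bar B(z,Kr)\subset B(z,r')$,
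\[
\osc_{B(u,r')}h\le\frac1{10}+\frac9{10}(1-c)\max_{|z-u|\le Kr'/4+r}\ \osc_{B(z,r')}h .
\]
Bounding the maximum by $1$ gives $\osc_{B(u,r')}h\le1-0.9c$ for all $u\in B(x,Kr'/3)$. Inserting this bound in the inequality for $u=x$ gives
\[
\osc_{B(x,r')}h\le0.1+0.9(1-c)(1-0.9c)\le1-1.3c .
\]

Now let $r^{(j)}=T_1^jr_*$, with $r_*$ dyadic and large. By ellipticity, every ball of radius $r_*$ is $c^{(0)}$-mixing for some $c^{(0)}\in(0,\frac12]$, since from each of its points the walk reaches the centre with probability bounded below. Put $c^{(j+1)}=\min(1.3c^{(j)},\frac12)$. Let $q_j$ be the probability that $B(0,r^{(j)})$ is not $c^{(j)}$-mixing, and $p_j$ the probability that $B(0,2Kr^{(j)})$ is not $\alpha$-good. Balls with centres $3Kr$ apart are independent, so
\begin{equation}\label{eq:rec}
q_{j+1}\le p_{j+1}+C_2q_j^2,
\end{equation}
with $C_2$ independent of $r_*$. For $r_*$ large, all the $p_j$ are at most $1/(4C_2)$. As $q_0=0$, induction gives $q_j\le1/(2C_2)$ and $q_{j+1}\le p_{j+1}+q_j/2$. Moreover $c^{(j)}=\frac12$ for large $j$. Finitely many choices of $r_*$ cover all large dyadic scales, and the lemma follows.
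\end{proof}

The next estimate is a Harnack inequality that tolerates a nearby singularity. What matters is that its exponent is smaller than $d$.

\begin{proposition}\label{prop:sup}
Outside a rare event, the following holds. Let $h\ge0$ be superharmonic in $B(0,20R)$, let $m=\min_{B(0,R)}h$, and let $y\in B(0,R)$. Then $h(y)\le CR^{d-1}m$. If moreover $h$ is harmonic in $B(y,t)$, with $1\le t\le R$, then
\[
h(y)\le C(R/t)^{d-1/2}\,m .
\]
\end{proposition}
\begin{proof}[Proof of Proposition \ref{prop:sup}]
We work on the events of Proposition \ref{prop:hit} at scale $2R$ and of Lemma \ref{lem:cross} for the mixing property. The first assertion is then known, and we may assume $m=1$. For $z\in B(0,2R)$ and $1\le s\le R$ we have
\begin{equation}\label{eq:low}
\min_{B(z,s)}h\le C_3(R/s)^{d-1},\qquad h(z)\le C_3R^{d-1}.
\end{equation}
Suppose that $M_0:=h(y)>C_4(R/t)^{d-1/2}$. Put $M_i=1.8^iM_0$, and let $s_i$ be the smallest integer power of two that is at least $LR\,(10C_3/M_i)^{1/(d-1)}$. Since $(d-\frac12)/(d-1)=1/(1-\gamma)$,
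\[
\sum_{i\ge0}w(s_i)\le CC_4^{-(1-\gamma)/(d-1)}\,t .
\]
Thus, for $C_4$ large, this sum is as small a multiple of $t$ as we wish, and $s_i\le R/L$ for all $i$.

We construct points $y_i\in B(y,t/2)$ with $y_0=y$, $h(y_i)\ge M_i$ and $|y_{i+1}-y_i|\le Cw(s_i)$. Given $y_i$, the second bound in \eqref{eq:low}, applied to $M_i\le h(y_i)$, shows that $s_i\ge L$. By the maximum principle, a path in $\{h\ge M_i\}$ leads from $y_i$ out of $B(y,t)$. By Lemma \ref{lem:cross}, it meets a mixing net ball $B(z,s_i)$ within distance $Cw(s_i)$ of $y_i$. The first bound in \eqref{eq:low} gives $\min_{B(z,s_i)}h\le M_i/10$. Hence $h$ oscillates by at least $0.9M_i$ on $B(z,s_i)$, and by at least $1.8M_i$ on $\bar B(z,Ks_i)\subset B(y,t/2)$. As $h\ge0$, the latter set contains a point $y_{i+1}$ with $h(y_{i+1})\ge M_{i+1}$.

So $h$ is unbounded on the finite set $B(y,t/2)$, a contradiction.
\end{proof}

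\begin{proposition}\label{prop:mean}
Let $0<\epsilon\le\frac12$. There is $c>0$ such that the following holds outside a rare event. Let $x\in B(0,R)$, $\rho\in[R/2,2R]$, $D=B(x,\rho)$ and $z\in B(x,(1-\epsilon)\rho)$. Then the function $h(y)=P^y_\omega(X\text{ hits }z\text{ before leaving }D)$ satisfies
\[
h(x)\ge cR^{1-d},\qquad \sum_{y\in D}h(y)\le(1+\epsilon)\,\#D\;h(x).
\]
\end{proposition}
\begin{proof}[Proof of Proposition \ref{prop:mean}]
Constants may depend on $\epsilon$. Let $R'=\eta R$, where $\eta\le\epsilon/50$ is a fixed negative power of two. For an integer $j$, let $E_j$ be the event on which:
\begin{itemize}
\item Proposition \ref{prop:sup} holds at scale $R'$ around the centre of every net ball of radius $R'$ centred in $B(0,4R)$;
\item all net balls of radii $2^{-i}R$, $0\le i\le j$, centred in $B(0,4R)$ are mixing;
\item $B(0,8R)$ is $(1/j)$-good.
\end{itemize}
For each fixed $j$, the complement of $E_j$ is rare.

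The function $h$ is superharmonic in $D$ and harmonic in $D\setminus\{z\}$. Take a net ball $B(u,R')$ with $|u-z|<R'/2$, so that $B(u,20R')\subset D$, and put $m=\min_{B(u,R')}h$. Apply Proposition \ref{prop:sup} at the points of $B(z,R'/2)$, and the maximum principle elsewhere. On $E_j$ we obtain
\begin{equation}\label{eq:dom}
1=h(z)\le CR^{d-1}m,\qquad h(y)\le Cm\Big(\frac R{1+|y-z|}\Big)^{d-1/2}\quad(y\in D).
\end{equation}
For large $j$, the walk from $x$ enters $B(u,R')$ before leaving $D$ with probability at least $c$. Hence $h(x)\ge cm$, and the first assertion follows.

We claim that for some $j$ the second assertion holds on $E_j$ whenever $R\ge4^j$. If not, take a sequence of counterexamples with $j\to\infty$ and rescale by $y\mapsto(y-x)/\rho$. Along a subsequence, $z$ converges to a point $\bar z$ of the open unit ball. On compact subsets of the unit ball minus $\bar z$, the functions $h/m$ are bounded by \eqref{eq:dom}. They are asymptotically equicontinuous there, because the mixing property halves the oscillation each time the radius is divided by $4K$. A further subsequence thus converges locally uniformly to a continuous function $f\ge0$. The bound in \eqref{eq:dom} is uniformly integrable, so $(m\,\#D)^{-1}\sum_Dh$ converges to the mean of $f$ over the unit ball.

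For $0<t<1$, superharmonicity shows that $h(x)$ is at least the expectation of $h$ at the exit point of $B(x,t\rho)$. The rescaled exit law converges to the uniform measure. So for $t\ne|\bar z|$, $\liminf h(x)/m$ is at least the mean of $f$ on the sphere of radius $t$. Integrating over $t$ and using $h(x)/m\ge c$, we get
\[
\limsup\frac{\sum_{y\in D}h(y)}{\#D\;h(x)}\le1,
\]
a contradiction.
\end{proof}

\subsection{The quenched localization of the cluster}

We use the abelian property \cite{DF}: the law of the final cluster is unchanged if walkers are paused and restarted later. Given $D=B(x,\rho)$, run $n$ walkers from $x$ in turn, and pause each one that leaves $D$ before settling. Let $A^D(n)\subset D$ be the set of sites occupied in this way.

\begin{lemma}\label{lem:inner}
On the event of Proposition \ref{prop:mean}, if $n\ge(1+3\epsilon)\#D$, then
\[
P_\omega\big(B(x,(1-\epsilon)\rho)\not\subset A^D(n)\big)\le Ce^{-cR}.
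\]
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:inner}]
Fix $z\in B(x,(1-\epsilon)\rho)$, and let every trajectory continue after its walker has settled. Let $N_1$ count the trajectories that hit $z$ before leaving $D$. Let $N_2$ count the settled walkers whose continuation hits $z$ before leaving $D$. If $z\notin A^D(n)$, then $N_1\le N_2$.

The variable $N_1$ is binomial with mean $nh(x)$. The continuations are conditionally independent and start from distinct sites of $D$. So $N_2$ is stochastically dominated by a sum of independent Bernoulli variables with mean $\sum_Dh\le(1+\epsilon)\#D\,h(x)$. Comparing both variables with $(1+2\epsilon)\#D\,h(x)$, Chernoff's bound gives
\[
P_\omega(N_1\le N_2)\le2e^{-c\,\#D\,h(x)}\le2e^{-cR}.
\]
We sum over $z$.
\end{proof}

Call $B(u,\ell)$ \textit{absorbing} if, for every $x\in B(u,\ell)$ and every set $S$ containing at least half of $B(x,\ell)$,
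\[
P^x_\omega\big(X\text{ hits }S\text{ before leaving }B(x,2\ell)\big)\ge c_* .
\]
This depends only on the environment in $B(u,3\ell)$.

\begin{lemma}\label{lem:abs}
For some $c_*>0$, the event that $B(0,R)$ is not absorbing is rare.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:abs}]
Apply Lemma \ref{lem:inner} with $\epsilon=\frac12$, $\rho=2R$ and $n=3\,\#D$. With probability at least $\frac12$, every site of $B(x,R)$ is occupied, each by a different walker that has not left $D$. Taking expectations, $n\,P^x_\omega(X\text{ hits }S\text{ before leaving }D)\ge\#B(x,R)/4$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:shape}]
Fix a small $\epsilon>0$. Consider an environment in which Proposition \ref{prop:mean} holds, as well as Lemma \ref{lem:cross} for the absorbing property. This excludes a rare event. Let $n$ satisfy $R\le r_n<2R$, and put $\rho_0=(1-2\epsilon)r_n$, so that $n\ge(1+3\epsilon)\#B(0,\rho_0)$.

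Run the $n$ walkers, pausing them when they leave $B(0,\rho_0)$. By Lemma \ref{lem:inner}, except with probability $Ce^{-cR}$, they fill $B(0,(1-3\epsilon)r_n)$. At most $a_0=C\epsilon n$ of them are then paused.

Put $a_i=(1-c_*/2)^ia_0$, and let $I$ be the first index with $a_I<\sqrt R$. For $i<I$, let $\ell_i$ be the smallest dyadic number with $\#B(0,\ell_i)\ge2a_i$, and put $\rho_{i+1}=\rho_i+8w(\ell_i)$. For $\epsilon$ small and $R$ large,
\[
L\le\ell_i\le R/L,\qquad \rho_I-\rho_0\le C\epsilon^{(1-\gamma)/d}R,
\]
where $L$ and $C$ do not depend on $\epsilon$.

At stage $i$ we restart the paused walkers one at a time, and pause them again when they leave $B(0,\rho_{i+1})$. Suppose there are at most $a_i$ of them. Throughout the stage, at most $a_i$ sites outside $B(0,\rho_i)$ are occupied. By Lemma \ref{lem:cross}, a walker cannot leave $B(0,\rho_{i+1})$ without first visiting a point $x$ of an absorbing net ball of radius $\ell_i$ with
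\[
\rho_i+3\ell_i\le|x|\le\rho_{i+1}-3\ell_i .
\]
At the first such visit, at least half of $B(x,\ell_i)$ is vacant. So each walker, conditionally on the past, settles during the stage with probability at least $c_*$. More than $a_{i+1}$ walkers remain with probability at most $e^{-ca_i}\le e^{-c\sqrt R}$.

There are $O(\log R)$ stages. After the last one, fewer than $\sqrt R$ walkers remain. The final cluster is connected, so it is contained in $B(0,\rho_I+C\sqrt R)$. Altogether, with $P_\omega$-probability at least $1-Ce^{-c\sqrt R}$,
\[
B(0,(1-3\epsilon)r_n)\subset A(n)\subset B\big(0,(1+C\epsilon^{(1-\gamma)/d})r_n\big).
\]
As $\epsilon$ is arbitrary, this proves the statement in probability. In the almost sure case, the rare events occur for finitely many $R$ only, and the quenched bounds are summable in $n$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{th:equiv}}

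Theorem \ref{th:shape} gives (c)$\Rightarrow$(d), and (d)$\Rightarrow$(a) is clear. We prove (a)$\Rightarrow$(b)$\Rightarrow$(c), and then the planar statement. The matrix $\Sigma$ does not change along this cycle, which also identifies $\nu$. From now on $R$ is real.

We shall use Donsker's theorem in the following form. Stopping times may depend on additional randomness independent of the walk.

\begin{lemma}\label{lem:donsker}
Let $\nu$ be a centred, compactly supported probability measure whose covariance is a positive multiple of $\Sigma$, and let $C$ be a constant. Consider a sequence of environments, starting points $x$ and scales $R\to\infty$. Assume that for all integers $1/\delta$ and $N$ there are stopping times $0=\sigma_0\le\dots\le\sigma_N$ such that:
\begin{itemize}
\item the increments $(X_{\sigma_i}-X_{\sigma_{i-1}})/(\delta R)$ converge jointly in law to independent variables with law $\nu$;
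\item with probability tending to one, the walk moves less than $C\delta R$ between consecutive stopping times.
\end{itemize}
Then $\cD(x,R)\to0$.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:donsker}]
Take $N=\delta^{-3}$. As $R\to\infty$, the rescaled trajectory up to $\sigma_N$ is within $O(\delta)$ of a polygonal line whose steps are $\delta$ times independent variables with law $\nu$. As $\delta\to0$, this line leaves the ball of radius $2$ with probability tending to one, and converges as a curve to Brownian motion. Stopping on the unit sphere is continuous at almost every Brownian curve.
\end{proof}

Statements in probability reduce to this deterministic one by extracting almost surely convergent subsequences.

\subsection{From the cluster to the walk}

Assume (a). The measure $\nu$ has compact support and a density bounded by one, so its covariance is nondegenerate. Choose $\eta_n\to0$ slowly. Call a site $x$ \textit{typical} if, with $P_\omega$-probability at least $1-\eta_n$, the set $(A_x(n)-x)/n^{1/d}$ lies in $[-C_0,C_0]^d$ and its empirical measure is within Prokhorov distance $\eta_n$ of $\nu$. Then $\IP(0\text{ is typical})\to1$. By stationarity, for each $k$, the number of atypical sites with $\|x\|_\infty\le kn^{1/d}$ is $o(n)$ in probability.

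Choose $J$ uniformly in $\{1,\dots,n\}$. The time $\sigma=\theta_J$ is a stopping time for the walk $X^J$, the additional randomness being $J$ and the earlier walks. If the source $x$ is typical, then $(X_\sigma-x)/n^{1/d}$ has a law close to $\nu$. Moreover, with probability at least $1-\eta_n$, the walk stays within $\ell^\infty$-distance $C_0n^{1/d}$ of $x$ until $\sigma$. Since a site holds at most one walker,
\[
P^x_\omega(X_\sigma=y)\le1/n\qquad\text{for every }y .
\]
Hence $X_\sigma$ is again typical with probability $1-o(1)$, and the construction can be repeated any fixed number of times. With $n=\lfloor(\delta R)^d\rfloor$, we obtain stopping times with the two properties of Lemma \ref{lem:donsker} for the walk started at $0$.

Suppose that $\nu$ has mean $v\ne0$. Letting $\delta\to0$, the law of large numbers shows that, with $P$-probability tending to one, the walk stays within $o(R)$ of the half-line $\R_+v$ until it leaves $[-2C_0R,2C_0R]^d$. Then all but $o(R^d)$ sites of $A(\lfloor R^d\rfloor)$ lie in a tube of length $O(R)$ and width $o(R)$. This is impossible, since the tube has $o(R^d)$ sites.

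So $\nu$ is centred, and Lemma \ref{lem:donsker} gives (IP) with $\Sigma$ proportional to the covariance of $\nu$. This proves (b).

\subsection{Absence of exceptional starting points}

Assume (b). The danger is that a walk started at an exceptional site might remain on exceptional sites. The bound on the diameter of the cluster excludes this.

Call $x$ \textit{$r$-spread} if, for every set $S$ with $\#(B(x,r)\setminus S)\le\vartheta r^d$, the walk from $x$ hits $S$ before leaving $B(x,r)$ with probability at least $\frac12$. This depends only on the environment in $B(x,r)$. Take $n=\lfloor(r/C)^d\rfloor$, with $C$ as in (b). If $P_\omega(A_x(n)\subset B(x,r))\ge\frac34$, then a uniformly chosen walker settles in $S$ without leaving $B(x,r)$ with probability at least $\frac34-\vartheta r^d/n$. For a small constant $\vartheta>0$, we deduce that
\begin{equation}\label{eq:spread}
\IP(0\text{ is }r\text{-spread})\to1\qquad(r\to\infty).
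\end{equation}

Call $B(x,r)$ \textit{$c$-escaping} if, from each of its points, the walk visits an $r$-spread site before leaving $B(x,4r)$ with probability at least $c$. This depends only on the environment in $B(x,5r)$.

\begin{lemma}\label{lem:esc}
The probability that $B(0,r)$ is $\frac12$-escaping tends to one as $r\to\infty$ through dyadic values.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{lem:esc}]
Let $r'=64r$, with $r$ large. Suppose that
\begin{itemize}
\item at most $\vartheta r^d$ sites of $B(x,5r')$ are not $r'$-spread;
\item among the net balls of radius $r$ centred in $B(x,4r')$, those that are not $c$-escaping have their centres within $11r$ of a single point.
\end{itemize}
Start the walk in $B(x,r')$, and consider its exit times from $B(x,r'+10ir)$, for $1\le i\le12$. For at least eight values of $i$, which depend only on $\omega$, every possible exit point lies in a $c$-escaping net ball. From there the walk reaches an $r$-spread site with probability at least $c$, and then an $r'$-spread site with probability at least $\frac12$. It does so before the next exit time. Hence $B(x,r')$ is $c'$-escaping, with
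\[
c'=1-(1-c/2)^8\ge\min(2c,\tfrac12).
\]

By \eqref{eq:spread} and Markov's inequality, the first condition fails with probability tending to zero. Let $r^{(j)}=64^jr_*$. By ellipticity, a ball of radius $r_*$ whose centre is $r_*$-spread is $c^{(0)}$-escaping for some $c^{(0)}>0$. Put $c^{(j+1)}=\min(2c^{(j)},\frac12)$, and let $q_j$ be the probability that $B(0,r^{(j)})$ is not $c^{(j)}$-escaping. These probabilities satisfy a recursion of the form \eqref{eq:rec}, with $p_j\to0$. Both $q_0$ and $\sup_jp_j$ are as small as we wish when $r_*$ is large. As in Lemma \ref{lem:mix}, it follows that $q_j\to0$, and finitely many choices of $r_*$ cover all large dyadic scales.
\end{proof}

Fix $k$, $\alpha>0$ and a small $\delta>0$, and take a dyadic $r\in[\delta R/2,\delta R]$. Let $S=\{x:\cD(x,2R)\le\alpha\}$. By Lemma \ref{lem:esc}, (IP) and stationarity, the following holds with probability tending to one: all net balls of radius $r$ centred in $B(0,(k+2)R)$ are $\frac12$-escaping, and $\#(B(0,(k+2)R)\setminus S)\le\vartheta r^d$.

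On this event, from any point of $B(0,(k+1)R)$, the walk hits $S$ before moving a distance $7r$ with probability at least $\frac14$. We repeat this $m=\lfloor\delta^{-1/2}\rfloor$ times. A walk started anywhere in $B(0,kR)$ thus hits $S$ before moving a distance $8\sqrt\delta R$, with probability at least $1-(3/4)^m$. From then on it is close to Brownian motion, by the definition of $S$ and the strong Markov property. Letting $\alpha$ and $\delta$ tend to zero proves (c).

\subsection{The planar case}\label{sec:plane}

Assume (IP). Then, for all $k$ and $\alpha$, the set $\{y':\cD(y',2R)\le\alpha\}$ is $o(R)$-dense in $B(0,kR)$, in the same mode of convergence. In probability, this follows from stationarity applied to a finite net. Almost surely, it follows from the ergodic theorem applied to the event $\{\sup_{r\ge r_1}\cD(0,r)\le\alpha\}$, which has positive probability for large $r_1$. So to each $y\in B(0,kR)$ we can attach a site $y'$ with $|y'-y|=o(R)$ and $\cD(y',2R)=o(1)$, uniformly in $y$.

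Let $f:\R^d\to[0,1]$ be Lipschitz and let $\tau$ be the exit time of $B(y,R)$. Let $h(u)$ be the expectation of $f((X_\tau-y)/R)$ under $P^u_\omega$. Then $h(y')$ converges to the mean of $f$ on the unit sphere. We claim that
\begin{equation}\label{eq:compare}
h(y)-h(y')\to0 .
\end{equation}

Let $d=2$. The maximum principle gives a path from $y$ to the complement of $B(y,R)$ on which $h\ge h(y)$. Planar Brownian motion started at the origin draws a loop around the origin in the annulus $\{\delta<|u|<\frac12\}$, in a way that is stable under small perturbations, with probability tending to one as $\delta\to0$. So with probability $1-o(1)$, the walk from $y'$ surrounds $y$ before time $\tau$, and therefore shares a vertex with the path. Optional stopping gives $h(y')\ge h(y)-o(1)$. The same argument for $1-f$ proves \eqref{eq:compare}.

Thus the rescaled exit law of $B(y,R)$, for the walk started at its centre, converges to the uniform measure, uniformly in $y\in B(0,kR)$. Lemma \ref{lem:donsker}, applied to successive exit times of balls of radius $\delta R$, gives (UIP). \qed

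\section{Proof of Corollary \ref{cor}}

By Theorem \ref{th:shape}, it suffices to check that (UIP) holds almost surely.

In case (1) we use \cite[Theorem 1.2]{BB}. It provides a symmetric nearest-neighbour kernel $p_\infty$, close to that of simple random walk, with the following property. For each $\eta>0$ there is a smoothing kernel of bounded range such that, for large $L$ and outside an event of probability $e^{-(\log L)^2}$, two laws are within $\eta$ in total variation after smoothing. They are the exit laws from the Euclidean ball of radius $L$ of the walk in $\omega$ and of the $p_\infty$-walk, both started at the centre.

Let $\Sigma$ be proportional to the covariance of $p_\infty$, and let $\nu$ be the exit law of the corresponding Brownian motion from the Euclidean unit ball. It is centred, with covariance proportional to $\Sigma$. By stationarity and the Borel--Cantelli lemma, almost surely the rescaled exit laws converge weakly to $\nu$, uniformly over centres within distance $L^2$ of the origin. Lemma \ref{lem:donsker} gives (UIP).

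In case (2), Lawler's theorem \cite{La} gives the quenched invariance principle with a nondegenerate diagonal covariance, and hence (IP) almost surely. Section \ref{sec:plane} used planarity only to prove \eqref{eq:compare}. Here \eqref{eq:compare} follows from the H\"older estimate of Kuo and Trudinger \cite{KT}: in a balanced environment satisfying (i), a function $h$ with values in $[0,1]$ that is harmonic in $B(y,R)$ satisfies $|h(y)-h(y')|\le C(|y-y'|/R)^c$.

In both cases $\Sigma$ is diagonal. Invariance under permutations of the coordinates forces it to be the identity. \qed

\end{document}
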